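\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\1{\mathbf{1}}
\def\e{\mathbf{e}}
\def\eps{\varepsilon}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}

\title{The noise sensitivity threshold in last-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ahlberg, Hillairet and Toropova proved that the travel time across an $n\times n$ square in geometric last-passage percolation decorrelates when the bits encoding the weights are resampled for a time $t\gg1/\log n$. It has been conjectured that it suffices to resample the weights themselves for a time $t\gg n^{-1/3}$. We prove this conjecture. We also find the exponent of decay: for $n^{-1/3}\ll t\le1$ the correlation is $(tn^{1/3})^{-1+o(1)}$. The proof shows that the noise removes a fixed proportion of the covariance at a positive fraction of the length scales involved, and makes no use of hypercontractivity.
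\end{abstract}

\section{Introduction}

A function of many independent variables is noise sensitive if resampling a small proportion of them leaves its new value almost uncorrelated with the old one. Once this is known, the next question is how small the proportion can be. For crossings in critical planar percolation, sensitivity was proved by Benjamini, Kalai and Schramm~\cite{BKS}. The threshold was found by Garban, Pete and Schramm~\cite{GPS}, and again, by another method, by Tassion and Vanneuville~\cite{TV}.

For growth models in the Kardar--Parisi--Zhang (KPZ) class the threshold is expected to be $n^{-1/3}$. Most results in this direction concern geodesics, following Chatterjee~\cite{Cha}. In Brownian last-passage percolation, Ganguly and Hammond~\cite{GH} showed that geodesics lose their overlap at time $n^{-1/3+o(1)}$. Bhatia~\cite{Bha} recently removed the $o(1)$, and listed the decorrelation of travel times beyond that scale as open. For geometric weights, Ahlberg, Deijfen and Sfragara~\cite{ADS} proved that the travel time is stable for $t\ll n^{-1/3}$ and that the overlap is $o(n)$ for $t\gg n^{-1/3}$. In the continuum, the directed landscape is known to be a black noise~\cite{HP,GGH}.

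Decorrelation of the travel time asks for more than a small overlap. The covariance at time $t$ is essentially the integral of the overlap over times $s\ge t$, and the general bound $O(n^{2/3}/s)$ on the overlap does not make this integral small compared with the variance. Ahlberg, Hillairet and Toropova~\cite{AHT} proved decorrelation for $t\gg1/\log n$, under a noise acting on a Bernoulli encoding of the weights. Their proof rests on hypercontractivity. When whole weights are resampled this tool is unavailable, and the question was left open even for fixed $t$. In this paper we determine the threshold for this noise.

\subsection{Main result}

Fix $p\in(0,1)$ and put $q=1-p$. Let $(\omega_v)_{v\in\Z^2}$ be independent with $\P(\omega_v=k)=pq^k$ for $k\ge0$. For $u\le v$, the {\bf travel time} $T(u,v)$ is the largest sum of weights along an up-right path from $u$ to $v$. We write $\gamma(u,v)$ for the upmost maximising path, or {\bf geodesic}, and $\pi(u,v)$ for the union of all geodesics. Let $\e_+=\e_1+\e_2=(1,1)$, $T_n=T(0,n\e_+)$ and $\pi_n=\pi(0,n\e_+)$.

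Let $\omega'$ be an independent copy of $\omega$, and let the set $Z$ contain each vertex independently with probability $1-e^{-t}$. The {\bf site-resampling noise} $\omega^t$ equals $\omega'$ on $Z$ and $\omega$ elsewhere. (It is denoted $\tilde\omega^t$ in~\cite{AHT}.) A superscript $t$ indicates that a quantity is computed from $\omega^t$.

\begin{theorem}\label{th:main}
For every $p\in(0,1)$ and $\eps>0$ there exist $0<c,C<\infty$ such that the following holds for all $n\ge1$ and $t\in(0,1]$, with $\theta=tn^{1/3}$.
\begin{enumerate}[label=(\roman*)]
\item If $\theta\le1$, then $c\,\theta\le1-\Corr(T_n,T_n^t)\le C\,\theta$.
\item If $\theta\ge1$, then $c\,\theta^{-1}\le\Corr(T_n,T_n^t)\le C\,\theta^{-1+\eps}$.
\end{enumerate}
In particular, $\Corr(T_n,T_n^{t_n})\to0$ if and only if $t_nn^{1/3}\to\infty$.
\end{theorem}

The upper bound in (i) goes back to~\cite{ADS}. The upper bound in (ii) proves the conjecture stated in~\cite{ADS} and in~\cite[Conjecture~1.7]{AHT}, and settles Problems~7.1 and~7.2 of~\cite{AHT}.

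In~\cite{AHT} the weights are written as $\omega_v=\min\{i\ge0:X_{v,i}=1\}$ with independent Bernoulli bits, and the {\bf bit-resampling noise} resamples each bit with probability $1-e^{-t}$. Part (i) of the next corollary extends the main theorem of~\cite{AHT} from $t\gg1/\log n$ to $t\gg n^{-1/3}$. Part (iv) solves their Problem~7.5.

\begin{corollary}\label{cor:main}
Let $\eps>0$, $t\le1$ and $\theta=tn^{1/3}\ge1$.
\begin{enumerate}[label=(\roman*)]
\item The correlation under bit-resampling is also at most $C\theta^{-1+\eps}$.
\item If $\theta\to\infty$, then $(T_n,T_n^t)$, centred and scaled, converges in law to a pair of independent GUE Tracy--Widom variables.
\item $\E|\pi_n\cap\pi_n^t|\le Cn\,\theta^{-2+\eps}$.
\item If $\mathcal F$ is generated by the bits $X_{v,i}$ with $i\ge1$, then $\Var(\E[T_n|\mathcal F])\le Cn^{1/3+\eps}$.
\end{enumerate}
\end{corollary}

\subsection{Losing covariance at many scales}

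We tile the plane by nested blocks of size $m\times m^{2/3}$. Since $T_n$ is increasing in the weights, its covariance splits into non-negative contributions from the blocks of any one scale, and each contribution splits further among sub-blocks.

Freeze the weights outside a block. If they are reasonably regular and bring the geodesic close to the block, then the block contributes $O(m^{2/3})$. In this situation we show that, with positive probability, the geodesics in the two environments share order $m$ vertices of the block. Increasing the noise in the block by order $m^{-1/3}$ therefore removes order $m^{2/3}$ from its contribution, which is a fixed proportion. Irregular scales do no harm, and with very high probability most scales are regular. This gives the bound $\theta^{-c}$, and with it the conjecture. Accumulating a gain over many scales against a known total is also the mechanism in~\cite{TV}. Positivity of the decomposition replaces the quasi-multiplicativity used there.

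To find the exponent, we use the bound $\theta^{-c}$ to show that the two environments behave independently at scales above $\ell=t^{-3}$. The two geodesics then have about $(n/\ell)^{1/3}$ blocks of scale $\ell$ in common. Each contributes $\ell^{2/3}$, for a total of $n^{2/3}/\theta$.

\subsection{Stability of geodesics}

The argument requires geodesics to survive noise of strength a small constant times $n^{-1/3}$. The box $B_m$ below has size of order $m\times m^{2/3}$ and is defined in Section~\ref{se:notation}.

\begin{theorem}\label{th:stab}
For every $\alpha>0$ there exists $\delta>0$ such that, for all large $n$ and $0\le s\le\delta n^{-1/3}$,
\[
\E\Big[\max_{u\in B_{\delta n},\ v\in n\e_++B_{\delta n}}\big|\gamma(0,n\e_+)\setminus\gamma^s(u,v)\big|\Big]\le\alpha n .
\]
\end{theorem}

For Brownian last-passage percolation with fixed endpoints, this is due to Bhatia~\cite{Bha}, who refined the argument of~\cite{GH}. Our proof has the same structure as his: excursions are compared at their own scale, wide ones produce near ties, and thin ones are too light. We supply the lattice estimates and the uniformity in the endpoints.

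\subsection{Organization of the article}

Section~\ref{se:cov} collects facts about covariances, and Section~\ref{se:reg} contains estimates for a single environment. We prove Theorem~\ref{th:stab} in Section~\ref{se:stab} and the bound $\theta^{-c}$ in Section~\ref{se:poly}. Section~\ref{se:exp} completes the proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:main}. Section~\ref{se:open} lists open problems.

\section{Covariances under site-resampling}\label{se:cov}

\subsection{Some notation}\label{se:notation}

The constants $c,C>0$ may change from line to line. They depend on $p$ and on parameters declared fixed. A family of random variables has {\bf exponential tails} if $\P(X\ge\lambda)\le Ce^{-c\lambda}$ uniformly over the family.

A vertex $v$ has {\bf height} $h(v)=v_1+v_2$ and {\bf offset} $x(v)=v_1-v_2$. We put $B_m=\{v:|h(v)|\le m,\ |x(v)|\le m^{2/3}\}$. With $\mu=(q+\sqrt q)/p$ and $\kappa=\sqrt q/p$, the shape function is $\mu h-\varphi$, where
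\[
\varphi=\kappa\big(h-\sqrt{h^2-x^2}\big),\qquad\frac{\kappa x^2}{2h}\le\varphi\le\frac{\kappa x^2}{h}.
\]
From now on, the {\bf weight} of a path is the sum of $\frac12(\omega_a+\omega_b)-\mu$ over its edges $ab$. Let $G(u,v)$ be the maximal weight from $u$ to $v$, so that
\[
G(u,v)=T(u,v)-\tfrac12(\omega_u+\omega_v)-\mu h(v-u).
\]
Then $G(u,w)+G(w,v)\le G(u,v)$, with equality if and only if $w\in\pi(u,v)$. For $D\subseteq\Z^2$ we write $\|X\|_D=\E[X^2|\omega_{D^c}]^{1/2}$.

\subsection{Decomposing the covariance}

Let $f=\sum_Sf_S$ be the Hoeffding (Efron--Stein) decomposition of a square-integrable function of finitely many weights. Then
\begin{equation}\label{eq:spec}
Q_t(f):=\Cov(f,f^t)=\sum_{S\ne\emptyset}e^{-t|S|}\E f_S^2 .
\end{equation}
Thus $\sqrt{Q_t}$ is a seminorm, and $Q_t(f)$ is decreasing and convex in $t$. The following is a form of Newman's inequality~\cite{New}.

\begin{lemma}\label{le:newman}
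If $g+f$ and $g-f$ are increasing, then $Q_t(f)\le Q_t(g)$.
\end{lemma}

\begin{proof}
Harris' inequality, applied given $Z$, shows that $\Cov(g+f,g^t-f^t)\ge0$. This covariance equals $Q_t(g)-Q_t(f)$.
\end{proof}

For a travel time $T=T(0,y)$ and $U\subseteq\Z^2$, put
\[
V(U):=\E\Var(T|\omega_{U^c})=\sum_{S\cap U\ne\emptyset}\E T_S^2 ,
\]
which is increasing and subadditive in $U$. Let $\tilde T$ be the travel time after resampling all of $U$. We can have $\tilde T<T$ only if $\gamma=\gamma(0,y)$ meets $U$. So for every event $\mathcal B$ determined by $\omega_{U^c}$,
\begin{equation}\label{eq:crude}
\E\big[\Var(T|\omega_{U^c})\1_{\mathcal B}\big]=\E\big[(T-\tilde T)_+^2\1_{\mathcal B}\big]\le4\|T-\E T\|_4^2\;\P(\mathcal B,\ \gamma\cap U\ne\emptyset)^{1/2}.
\end{equation}

\subsection{Covariance and overlap}

For a finite set $D$ and fixed configurations $\eta,\eta'$ outside $D$, define
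\[
C_D(s)=C_D(s;\eta,\eta'):=\Cov\big(T(\eta,\omega_D),\,T(\eta',\omega^s_D)\big).
\]
The next lemma is a version of the covariance formulas of~\cite{Cha,ADS}.

\begin{lemma}\label{le:overlap}
We have $C_D(s)\ge0$ and
$-C_D'(s)\ge pqe^{-s}\,\E\big|D\cap\pi(\eta,\omega_D)\cap\pi(\eta',\omega_D^s)\big|$.
\end{lemma}

\begin{proof}
The covariance is affine in the probability $e^{-s}$ that a given $v\in D$ is not resampled. Condition on both configurations off $v$. Up to constants, the two travel times are $(\omega_v-k)_+$ and $(\omega^s_v-k')_+$, where $k,k'\ge0$ are the least weights that put $v$ on a geodesic. Hence
\[
-C_D'(s)=e^{-s}\sum_{v\in D}\E\Cov_{\omega_v}\big((\omega_v-k)_+,(\omega_v-k')_+\big).
\]
Write this covariance using two independent copies of $\omega_v$, and keep only the case where one is $0$ and the other exceeds $k\vee k'$. This gives the lower bound $pq\cdot q^{k\vee k'}$. The conditional probability that $v$ lies in both sets $\pi$ is at most $q^{k\vee k'}$. Finally, $C_D$ decreases to $0$, so it is non-negative.
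\end{proof}

\begin{lemma}\label{le:moments}
Let $G=G(u,v)$ and $d=h(v-u)\ge1$. Then $\E(G-G^s)^2\le Csd$, and $\|G-G^s\|_r\le C_r(1+\sqrt{sd})$ for every $r\ge2$.
\end{lemma}

\begin{proof}
We iterate a Poincar\'e inequality, as in~\cite{AS}. Put $\partial f(k)=(f(k)-f(k-1))\1_{k\ge1}$. For a geometric variable $X$ we have $f(X)-f(0)=\sum_{i\ge0}\partial f(X-i)$ and $\|\partial f(X-i)\|_2=q^{i/2}\|\partial f(X)\|_2$. So $\Var f(X)\le C\,\E[\partial f(X)^2]$, and this inequality tensorises.

Let $\E_Z$ integrate out the weights in $Z$. Put $X=G-\E_ZG$ and $\nu=|Z\cap\gamma(u,v)|$. Lowering one weight by $1$ changes $G$ by at most $1$, and does not change it if the vertex is off $\gamma(u,v)$. Therefore $\E_ZX^2\le C\E_Z\nu$ and
\[
\E_ZX^{2r}\le(\E_ZX^r)^2+C_r\,\E_Z\big[\nu(|X|+1)^{2r-2}\big].
\]
Young's inequality and induction over $r=2^j$ give $\E_ZX^{2r}\le C_r(1+\E_Z\nu^r)$. To conclude, note that $\nu$ is binomial with parameters $d+1$ and $1-e^{-s}$, and that $G^s-\E_ZG$ has the law of $X$.
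\end{proof}

\section{Regularity of travel times}\label{se:reg}

We use the following results of Johansson~\cite{Joh} and Baik, Deift, McLaughlin, Miller and Zhou~\cite{BDMMZ}. See the appendix of~\cite{BGHH} for the uniform upper tail and the sign of the mean.
\begin{enumerate}[label=(E\arabic*)]
\item For fixed $\delta>0$, the variables $h(v)^{-1/3}|G(0,v)+\varphi(v)|$, for $v\neq0$ with $|x(v)|\le(1-\delta)h(v)$, have exponential tails.
\item $n^{-1/3}G(0,n\e_+)$ converges in law to a positive multiple of the GUE Tracy--Widom law, which has full support and negative mean.
\end{enumerate}
In particular $\Var T_n\asymp n^{2/3}$, and $\E G(0,n\e_+)\le-cn^{1/3}$ for large $n$. The techniques of this section are close to those of~\cite{BSS14,BSS19}. The form we need is the joint estimate over many scales in Proposition~\ref{pr:multi}.

\subsection{A uniform estimate}

Fix $\sigma\in(0,1/2]$, to be chosen in Lemma~\ref{le:det}. Let $A(U,m)$ be the least $\lambda\ge1$ such that
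\[
|G(u,v)+\varphi(v-u)|\le\sigma\varphi(v-u)+\lambda m^{1/3}
\]
whenever $u\le v$, $h(v-u)\le m$ and one of $u,v$ lies in $U$. For such pairs, with $A=A(U,m)$,
\begin{equation}\label{eq:unif}
-2\kappa\frac{x(v-u)^2}{h(v-u)}-Am^{1/3}\le G(u,v)\le-\frac\kappa4\frac{x(v-u)^2}{h(v-u)}+Am^{1/3}.
\end{equation}
We shall often use the following consequence. If $u,v\in U$, $cm\le h(v-u)\le m$ and $|x(v-u)|\le\Lambda m^{2/3}$, then the offset along any geodesic from $u$ to $v$ varies by at most $C(\Lambda+\sqrt A)m^{2/3}$.

\begin{lemma}\label{le:unif}
The variables $A(B_m,m)$, $m\ge1$, have exponential tails.
\end{lemma}

\begin{proof}
We first extend (E1) to all non-zero $v\ge0$, in the form
\begin{equation}\label{eq:onept}
\P\big(|G(0,v)+\varphi(v)|\ge\tfrac\sigma4\varphi(v)+\lambda h(v)^{1/3}\big)\le Ce^{-c\lambda}.
\end{equation}
If $v_2\le\delta v_1$, then $T(0,v)$ lies between the i.i.d.\ sum $T(0,(v_1,0))$ and $T(0,(v_1,\lceil\delta v_1\rceil))$. Apply Chernoff's bound and (E1) to these. For large $v_1$ the centring changes by $O(\sqrt\delta v_1)$, which for small $\delta$ is absorbed by $\frac\sigma8\varphi(v)\ge cv_1$. The other axis is symmetric.

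By symmetry we may take $u\in B_m$. Put $d=h(v-u)$. If $|x(v-u)|\ge d/2$, then $\frac\sigma2\varphi(v-u)+\lambda m^{1/3}\ge c(\lambda+m^{2/9})d^{1/3}$. A union bound in~\eqref{eq:onept} covers these $O(m^4)$ pairs.

For the other pairs, let $\mathbb M_i=\{a:h(a)\in8^i\Z,\ x(a)\in4^i\Z\}$ and fix a large $J$. Consider the event that
\begin{equation}\label{eq:mesh}
|G(a,b)+\varphi(b-a)|\le\tfrac\sigma4\varphi(b-a)+2^{i/2}m^{1/6}\Big(\lambda+\frac{|x(a)|+|x(b)|}{m^{2/3}}\Big)
\end{equation}
whenever $8^i\le m$ and $a\le b$ in $\mathbb M_i$ satisfy $|h(a)|\le3m$ and $h(b-a)\le J8^i$. For at most $Ck^2(m/8^i)^4$ pairs the last fraction lies in $[k-1,k)$. Each of them fails with probability at most $C\exp(-c(m/8^i)^{1/6}(\lambda+k-1))$. So the event has probability at least $1-Ce^{-c\lambda}$.

On this event, let $i\ge0$ be minimal with $d\le J8^i/2$. Starting from $u^0=u$, choose $u^j\in\mathbb M_j$ with $8^j\le h(u^j-u^{j-1})\le2\cdot8^j$ and $|x(u^j-u^{j-1})|\le4^j$. Define $u^{-j}$ in the same way going downwards, and define $v^{\pm j}$ likewise. Summing~\eqref{eq:mesh} along these chains shows that $G(u,u^i)$, $G(u^{-i},u)$, $G(v,v^i)$ and $G(v^{-i},v)$ are at least $-E$, where $E=C(\lambda m^{1/3}+|x(v-u)|m^{-1/3})$. Hence
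\[
G(u^i,v^{-i})-2E\le G(u,v)\le G(u^{-i},v^i)+2E .
\]
Apply~\eqref{eq:mesh} to both sides. We have $|\varphi(v^{\pm i}-u^{\mp i})-\varphi(v-u)|\le(C/J)\varphi(v-u)+Cd^{1/3}$. Any constant multiple of $|x(v-u)|m^{-1/3}$ is at most $\frac\sigma4\varphi(v-u)+Cm^{1/3}$. For large $J$ this gives the required bound, with $C\lambda$ in place of $\lambda$.
\end{proof}

\subsection{Travel times from a distant source}

Let $M$ be a large power of $8$, and put $m_k=M^k$ and $m_{-1}=0$. Consider $o\le z$ with $d=h(z-o)$ and $|x(z-o)|\le\Lambda d^{2/3}\le d/2$, where $\Lambda\ge1$. Let $k^*$ be the largest $k$ with $4m_k\le d$. Write $F=G(o,\cdot)$ and $z_k=z-m_k\e_+$. For $k\le k^*$, let $\cR_k$ be the least $\lambda\ge1$ such that for every $w\in z+B_{m_k}$:
\begin{itemize}
\item $|F(w)-F(z_k)|\le\lambda m_k^{1/3}$;
\item every geodesic from $o$ to $w$ has offset within $\lambda m_k^{2/3}$ of $x(z)$ at all heights from $h(z_k)$ on.
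\end{itemize}
We write $\cR'_k$ for the reflected quantity, which concerns travel times to a target above $z$. It obeys the same estimates.

Translate so that $z=0$. The $k$th {\bf slab} is $\{2m_{k-1}\le|h|\le2m_k\}$. Let $A_k$ be the least $\lambda\ge1$ such that, for all $u\le v$ in the same half of this slab,
\[
|G(u,v)+\varphi(v-u)|\le\sigma\varphi(v-u)+\lambda m_k^{1/3}+m_k^{1/6}|x(u)|^{1/4}.
\]
The variable $A_k$ depends only on the $k$th slab. Covering the slab by boxes and applying Lemma~\ref{le:unif} shows that the $A_k$ have exponential tails. Define
\[
\bar A_k=\sum_{i\le k}2^{i-k}A_i,\qquad H_{k^*}=\Lambda^2+A(\{o\},d-2m_{k^*}),\qquad H_{k-1}=\tfrac12(H_k+A_k).
\]
Note that $H_k$ does not depend on the weights in $B_{m_k}$.

\begin{lemma}\label{le:det}
If $M$ is large and $\sigma=M^{-1/2}$, then $\cR_k\le C(H_k+\bar A_k)$ on the event $\{H_k\le cm_k^{2/3}\}$. On that event we therefore also have $\|\cR_k\|_D\le C(H_k+\|\bar A_k\|_D)$ for every $D\subseteq z+B_{m_k}$.
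\end{lemma}

\begin{proof}
Write $m=m_k$ and $\kappa_1=\kappa/64$, and put
\[
Y_k=m^{-1/3}\max\big\{F(u)-F(z_k)-\kappa_1x(u)^2/m:\ u\ge o,\ h(u)=-2m\big\}\ge0 .
\]
Let a geodesic from $o$ to $w\in B_m$ cross height $-2m$ at $u$, and let $X$ be its largest absolute offset from there on. Cut it at the slab boundaries and at a vertex where $X$ is attained. By Cauchy--Schwarz,
\[
G(u,w)\le C\bar A_km^{1/3}+Cm^{1/6}X^{1/4}-\frac{\kappa(X-m^{2/3})_+^2}{12m}\le C\bar A_km^{1/3}-\frac{2\kappa_1X^2}m .
\]
Cutting the straight segment from $z_k$ to $w$ at the slab boundaries gives $G(z_k,w)\ge-C\bar A_km^{1/3}$. Thus
\[
-C\bar A_km^{1/3}\le F(w)-F(z_k)\le(Y_k+C\bar A_k)m^{1/3}-\kappa_1X^2/m,
\]
and so $\cR_k\le C(Y_k+\bar A_k)$.

It remains to show that $Y_k\le CH_k$. For $k=k^*$ this follows from~\eqref{eq:unif}. We claim that
\begin{equation}\label{eq:rec}
Y_{k-1}\le\tfrac12Y_k+C_MA_k\qquad\text{whenever }Y_k+A_k\le cm_k^{2/3}.
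\end{equation}
Since $H_i+A_i\le2^{i-k}H_k$ for $i>k$, the lemma then follows by downward induction.

In the proof of~\eqref{eq:rec}, the constants $c,C$ do not depend on $M$. Let $v$ attain the maximum in $Y_{k-1}$, and let a geodesic from $o$ to $v$ cross height $-2m$ at $u$. Put $a=x(u)$, $b=x(v)$ and $E=(Y_k+A_k)m^{1/3}$. Using $F(z_{k-1})\ge F(z_k)-E$ and $(a-b)^2\ge a^2/2-b^2$, we get
\[
\kappa_1Mb^2/m\le F(v)-F(z_{k-1})\le CE+Cb^2/m-2\kappa_1a^2/m .
\]
For large $M$ this gives $a^2\le CEm$ and $b^2\le CEm/M$. In particular $|a|,|b|\le m/4$ when $E\le cm$. Then $u\le z_{k-1}$, and
\begin{align*}
F(v)-F(z_{k-1})&\le G(u,v)-G(u,z_{k-1})\\
&\le C\,\frac{|b|(|a|+|b|)+\sigma(a^2+b^2)}m+2A_km^{1/3}+2m^{1/6}|a|^{1/4}.
\end{align*}
Dividing by $m_{k-1}^{1/3}$ yields $Y_{k-1}\le CM^{-1/6}Y_k+CM^{1/3}(A_k+Y_k^{1/8})$. This implies~\eqref{eq:rec} for large $M$, because $A_k\ge1$.
\end{proof}

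The values of $M$ and $\sigma$ are now fixed.

\begin{proposition}\label{pr:reg}
Let $C\Lambda^2\le\lambda\le cm^{2/3}$. Each of the following holds with probability at least $1-Ce^{-c\lambda}$.
\begin{enumerate}[label=(\roman*)]
\item If $m=m_k$ with $k\le k^*$, then $\cR_k\le\lambda$.
\item If $m\le cd$, then $|G(u,v)-G(o,z)|\le\lambda m^{1/3}$ for all $u\in o+B_m$ and $v\in z+B_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) holds because $H_k-\Lambda^2$ and $\bar A_k$ have exponential tails. For (ii), take $m$ an integer and put $o^\pm=o\pm m\e_+$ and $z^\pm=z\pm m\e_+$. By superadditivity and~\eqref{eq:unif}, all the $G(u,v)$ lie between $G(o^+,z^-)-Am^{1/3}$ and $G(o^-,z^+)+Am^{1/3}$, where $A$ has exponential tails. Compare both of these travel times with $G(o^-,z^-)$, using (i) and its reflection for the least $m_k\ge2m$.
\end{proof}

\begin{proposition}\label{pr:multi}
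For every $B$ there exists $L$ such that the following holds for large $K$. Let $K\le k_0$, $k_1=k_0+K\le k^*$ and $\Lambda\le K^{20}$, and fix sets $D_k\subseteq z+B_{m_k}$. With probability at least $1-e^{-BK}$, the bound $\cR_k+\|\cR_k\|_{D_k}\le L/2$ fails for at most $K/6$ values of $k\in(k_0,k_1]$.
\end{proposition}

\begin{proof}
Outside an event of probability $CKe^{-cK^2}$, we have $H_k\le\Lambda^2+K^2\le cm_k^{2/3}$ throughout the range. Then Lemma~\ref{le:det} applies, and $2^{k-k_1}H_{k_1}\le1$ for all but $O(\log K)$ values of $k$. Moreover,
\[
\sum_{k_0<k\le k_1}\big(H_k-2^{k-k_1}H_{k_1}+\bar A_k+\|\bar A_k\|_{D_k}\big)\le\sum_{i\le k_1}\xi_i .
\]
Here $\xi_i$ is a linear combination of $A_i$ and the variables $\|A_i\|_{D_k}$, with non-negative coefficients of total at most $C2^{-(k_0-i)_+}$. By Jensen's inequality $\E\|A_i\|_D^r\le\E A_i^r$ for $r\ge2$, so all these variables have exponential tails. Each $\xi_i$ depends only on the $i$th slab, and non-consecutive slabs are disjoint. By Chernoff's bound, for a large $L'$ the sum exceeds $L'K$ with probability at most $\frac12e^{-BK}$. Otherwise at most $K/7$ of the non-negative terms on the left exceed $7L'$.
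\end{proof}

\subsection{Discarding the corners}

Let $N=h(y)$ and $|x(y)|\le\Lambda N^{2/3}$. Let $\mathcal L(r,\lambda)$ be the set of $z$ such that both $v=z$ and $v=y-z$ satisfy $h(v)\ge r$ and $|x(v)|\le\lambda h(v)^{2/3}$.

\begin{lemma}\label{le:lens}
If $r\le cN$ and $C\Lambda^2\le\lambda\le cr^{2/3}$, then $T(0,y)$ satisfies
\[
V(\mathcal L(r,\lambda)^c)\le C\lambda^2r^{2/3}+CN^{2/3}(N/r)e^{-c\lambda}.
\]
\end{lemma}

\begin{proof}
By symmetry and subadditivity it suffices to treat the conditions on $v=z$. The geodesic meets $\{h\ge r,\ |x|>\lambda h^{2/3}\}$ with probability at most $C(N/r)e^{-c\lambda}$. For heights up to $cN$ this is the reflection of Proposition~\ref{pr:reg}(i), and for larger heights it follows from~\eqref{eq:unif}. Now apply~\eqref{eq:crude} and (E1).

The variable $G(\lceil r\rceil\e_+,y)$ does not depend on $\{h<r\}$. Its difference from $G(0,y)$ has $L^4$ norm at most $C\Lambda^2N^{1/3}$. By Proposition~\ref{pr:reg}(ii), this difference exceeds $\lambda r^{1/3}$ in absolute value with probability at most $Ce^{-c\lambda}$. This bounds $V(\{h<r\})$.
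\end{proof}

\section{Stability of geodesics}\label{se:stab}

Fix $\alpha\in(0,1/10)$ and let $n$ be large. Write $\gamma=\gamma(0,n\e_+)$, and let $(X_j,j)$ be the last vertex of $\gamma$ in row $j$.

\subsection{Near ties}

Fix $j$ with $\alpha n/4\le j\le(1-\alpha/4)n$. For $0\le i\le n$ put $f(i)=T(0,(i,j))$ and $g(i)=T((i,j+1),n\e_+)$. The {\bf deficit} of the edge from $(i,j)$ to $(i,j+1)$ is $T_n-f(i)-g(i)$. The next proof uses a one-sided, discrete form of the Gibbs resampling of~\cite{CH}.

\begin{lemma}\label{le:ties}
Let $r\le cn^{2/3}$ be an integer, $C\le\lambda\le c\sqrt r$ and $\beta\ge1$. The probability that some such edge with $|i-X_j|\ge2r$ has deficit at most $\beta$ is at most $C\lambda\beta r^{-1/2}+C(n^{2/3}/r)e^{-c\lambda}$.
\end{lemma}

\begin{proof}
The RSK correspondence associates with the columns of $[0,n]\times[0,j]$ a sequence of interlacing partitions $\nu^0\prec\dots\prec\nu^n$ with $\nu_1^i=f(i)$. The probability of such a sequence depends only on $\nu^n$; see~\cite{Joh}. The constraints on the first parts are $\nu_1^{i+1}\ge\nu_1^i\ge\nu_2^{i+1}$. Replacing the first parts by larger ones therefore shows that
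\begin{equation}\label{eq:incr}
\P(f=f_0)\le\P(f=f_1)
\end{equation}
for non-decreasing integer sequences $f_0\le f_1$ with $f_0(n)=f_1(n)$.

For a multiple $b$ of $r$, put $S=f(b)-f(b-r)$, $S'=f(b+2r)-f(b+r)$ and
\[
\Delta_b=\max_{i\in[b,b+r]}(f+g)(i)-\max_{i\notin(b-r,b+2r)}(f+g)(i).
\]
Call $b$ typical if $S$ and $S'$ are within $\lambda\sqrt r$ of $\mu r$. We claim that, for integers $e$ and $1\le k\le\sqrt r/\lambda$,
\begin{equation}\label{eq:shift}
\P(\Delta_b=e,\ b\text{ typical})\le C\,\P(\Delta_b=e+k).
\end{equation}

Fix $g$, which is independent of $f$. Fix also the values of $f$ outside $(b-r,b+2r)$ and its increments in $[b,b+r]$. Then $S+S'$ and $\Delta_b-S$ are fixed. Given $S$, the function $f$ is specified by compositions of $S$ and of $S'$ into $r$ non-negative parts. There are $N(S)N(S')$ choices, where $N(S)=\binom{S+r-1}{r-1}$. P\'olya's urn couples uniform compositions of $S$ and $S+1$ monotonically. So by~\eqref{eq:incr}, the average of $\P(f=\cdot)$ over these choices is non-decreasing in $S$. For $|S-\mu r|\le2\lambda\sqrt r$,
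\[
\frac{N(S+1)}{N(S)}=\frac{S+r}{S+1}=\Big(1+\frac1\mu\Big)\big(1+O(\lambda/\sqrt r)\big).
\]
Hence $N(S+k)N(S'-k)\ge cN(S)N(S')$ when $b$ is typical, which proves~\eqref{eq:shift}.

Averaging over $k$ and summing over $e$ gives
\[
\P(0\le\Delta_b\le\beta,\ b\text{ typical})\le C\lambda\beta r^{-1/2}\,\P(\Delta_b>0).
\]
At most three values of $b$ have $\Delta_b>0$. On the event in the lemma, $0\le\Delta_b\le\beta$ for the $b$ with $X_j\in[b,b+r)$. By~\eqref{eq:unif}, this $b$ satisfies $|b-j|\le c\sqrt\lambda\,n^{2/3}$ except with probability $Ce^{-c\lambda}$. By Proposition~\ref{pr:reg}(ii) with $m=r^{3/2}$, each $b$ in that range is typical except with probability $Ce^{-c\lambda}$. A union bound completes the proof.
\end{proof}

\subsection{Thin excursions}

Consider a {\bf window} of rows $j_i=j_0+i\ell$, $0\le i\le J$, and put $w_i=(X_{j_i},j_i)$. Call the window {\bf thin} if $|x(w_i-w_{i-1})|\le\ell/2$ for all $i$, and there is a path from row $j_0$ to row $j_J$ which
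\begin{itemize}
\item is disjoint from $\gamma$;
\item has its last vertex in row $j_i$ within distance $2c_0\ell^{2/3}$ of $w_i$ for every $i$, and starts at this vertex for $i=0$;
\item has $\omega^s$-weight at least $-c_0J\ell^{1/3}$.
\end{itemize}

\begin{lemma}\label{le:thin}
If $c_0$ is small, then for large $\ell$ and all $J\ge1$ and $s\ge0$, a window is thin with probability at most $C/J$.
\end{lemma}

\begin{proof}
Fix a path $\gamma_0$. The event $\{\gamma=\gamma_0\}$ is decreasing in the weights off $\gamma_0$ and does not involve $(Z,\omega')$. The existence of a path as above, relative to $\gamma_0$, is increasing in the weights off $\gamma_0$ and does not involve those on $\gamma_0$. By Harris' inequality the two events are negatively correlated. We may therefore treat the $w_i$ as deterministic.

Put $m=\lceil(2c_0)^{3/2}\ell\rceil$ and $w_i^\pm=w_i\pm m\e_+$. By superadditivity, the path has weight at most $\sum_{i=1}^J\xi_i$, where
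\[
\xi_i=G^s(w_{i-1}^-,w_i^+)-\min_{a\in w_{i-1}+B_m}G^s(w_{i-1}^-,a)-\min_{b\in w_i+B_m}G^s(b,w_i^+).
\]
Concatenating $(v_1,v_2)$ with $(v_2,v_1)$ shows that $\E G(0,v)\le\frac12\E G(0,h(v)\e_+)\le-ch(v)^{1/3}$ for large $h(v)$. With Lemma~\ref{le:unif}, this gives $\E\xi_i\le-c\ell^{1/3}+Cm^{1/3}\le-2c_0\ell^{1/3}$. The $\xi_i$ have a bounded range of dependence and variance $O(\ell^{2/3})$. Chebyshev's inequality concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th:stab}}

We prove the bound with $10\alpha$ in place of $\alpha$, taking $\delta$ small and then $n$ large. Let $\gamma'=\gamma^s(u,v)$. None of the events below depends on the choice of $u$ and $v$.

Cut $\gamma$ at the vertices it shares with $\gamma'$. A piece, from $a$ to $b$ say, is an {\bf excursion} if it has a vertex off $\gamma'$. Its duration is $h(b-a)$. The corresponding piece of $\gamma'$ runs from $a'$ to $b'$. Here $a'=a$ unless $a=0\notin\gamma'$, in which case $a'=u$, and similarly for $b'$. We discard the excursions with $h(b)<4\alpha n$ or $h(a)>(2-4\alpha)n$, which cover at most $8\alpha n+2$ vertices. A remaining excursion with $(a',b')\ne(a,b)$ has duration at least $4\alpha n$.

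\medskip\noindent\emph{Short excursions.} Suppose that the duration is less than $2n^{1/4}$. One of the two pieces has an interior vertex in $Z$, since otherwise both would be the upmost geodesic from $a$ to $b$ in $\omega$. The set $Z$ is independent of $\omega$, and also of $\omega^s$. By Chernoff's bound, with probability $1-o(1)$ we have $|Z\cap(\gamma\cup\gamma')|\le Cn^{2/3}$ for all $u,v$. So short excursions contribute $o(n)$ in expectation.

\medskip\noindent\emph{Long excursions.} Let $d\in[n^{1/4},2n]$ be a power of $2$, and consider durations in $[d,2d)$. Put
\[
\zeta=(\delta d/n)^{1/1000},\quad m=\zeta^{24}d,\quad J=\lceil\zeta^{-3}\rceil,\quad\ell=\lfloor d/(20J)\rfloor,\quad r=\lfloor c_0\ell^{2/3}\rfloor .
\]
Note that $n/d\le\zeta^{-1000}$ and $\zeta^{-1}\le d^{1/250}$. For small $\delta$ we always have $a'\in a+B_m$ and $b'\in b+B_m$. Let $U=\{|h|\le3n,\ |x|\le\zeta^{-1}n^{2/3}\}$. With probability at least $1-C\zeta$, the following hold.
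\begin{enumerate}[label=(\alph*)]
\item $A(U,3d)\le\zeta^{-1/10}$ in both environments, $|x|\le\zeta^{-1/30}n^{2/3}$ along $\gamma$, and $\omega^s\le\log^2n$ on $[-n,2n]^2$.
\item For $k\in\{2d,3\ell\}$, any $w\le w'$ on $\gamma$ with $h(w')\ge\alpha n$ and $h(w'-w)\le k$ satisfy $|x(w'-w)|\le\zeta^{-1/10}k^{2/3}$.
\item If $w\in U$, $d/5\le h(w'-w)\le3d$ and $|x(w'-w)|\le\zeta^{-1/5}d^{2/3}$, then $|G(w,w')-G^s(\tilde w,\tilde w')|\le C\zeta^7d^{1/3}$ for all $\tilde w\in w+B_m$ and $\tilde w'\in w'+B_m$.
\end{enumerate}
Indeed, (a) and (b) follow from Lemma~\ref{le:unif} and Proposition~\ref{pr:reg}(i), by union bounds over $\zeta^{-C}$ boxes. For $k\ge cn$, (b) already follows from (a). For (c), round $w,w'$ to a mesh of translates of $B_m$, which leaves $\zeta^{-C}$ pairs. By Proposition~\ref{pr:reg}(ii) at scale $3m$ with $\lambda=\zeta^{-1}$, rounding costs at most $C\zeta^7d^{1/3}$. For a fixed pair, Lemma~\ref{le:moments} gives $\|G-G^s\|_j\le C_j\zeta^8d^{1/3}$ for every $j$. Markov's inequality with a large $j$ pays for the union bound.

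Assume (a)--(c), and consider an excursion of duration in $[d,2d)$. By (b) and~\eqref{eq:unif}, both pieces stay within offset $C\zeta^{-1/10}d^{2/3}$ of $a$. The middle half of the height interval $[h(a),h(b)]$ lies in $[\alpha n,(2-\alpha)n]$. Within this middle half, both paths cross some common window with $j_0\in J\ell\Z$. Different excursions give different windows.

Let $ww'$ be an upward edge of $\gamma'$ leaving a row of this window. By (a) and three applications of (c),
\[
G(a,w)+G(w,w')+G(w',b)\ge G^s(a',b')-C\zeta^7d^{1/3}-\log^2n\ge G(a,b)-\zeta^6d^{1/3}.
\]
Since $a,b\in\gamma$, the edge has deficit at most $\beta=\zeta^6d^{1/3}$. By~\eqref{eq:unif}, the $\omega^s$-weight of $\gamma'$ across the window is at least $-C\zeta^{-1/5}d^{1/3}\ge-c_0J\ell^{1/3}$. By (b), $|x(w_i-w_{i-1})|\le\ell/2$. So either the window is thin, or the event of Lemma~\ref{le:ties} occurs in one of the rows $j_i$.

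Take $\lambda=\zeta^{-1}$ and note that $\sqrt r\asymp\zeta d^{1/3}$. For a fixed window, Lemmas~\ref{le:ties} and~\ref{le:thin} bound the probability of this alternative by $CJ\zeta^4+C/J\le C\zeta$. There are $O(n/d)$ windows, so these excursions contribute at most $C\zeta n$ in expectation. Summing over $d$ gives $C\delta^{1/1000}n\le\alpha n$.\qed

\section{Polynomial decay of the correlation}\label{se:poly}

The following theorem already proves the conjecture. We allow the endpoint to lie off the diagonal, for use in Section~\ref{se:exp}.

\begin{theorem}\label{th:poly}
There exist $0<c,C<\infty$ such that the following holds. Let $t\le1$, $N=h(y)$, $R=tN^{1/3}\ge C$ and $|x(y)|\le(\log R)^6N^{2/3}$. Then $Q_t(T(0,y))\le CN^{2/3}R^{-c}$.
\end{theorem}

\subsection{Good blocks}

Write $T=T(0,y)$, $\gamma=\gamma(0,y)$, $F=G(0,\cdot)$ and $F'=G(\cdot,y)$. A {\bf block} of level $k$ is a set
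\[
D=\{v:\ im\le h(v)<(i+1)m,\ \ jm^{2/3}\le x(v)<(j+1)m^{2/3}\},\qquad m=m_k .
\]
Blocks of different levels are nested. We only consider blocks whose vertices lie strictly between $0$ and $y$. Fix $L\ge1$. A configuration $\eta$ outside $D$ is {\bf good} if there are numbers $a,a'$ such that:
\begin{enumerate}[label=(G\arabic*)]
\item the variable $O=\max_{w\in D}\big(|F(w)-a|\vee|F'(w)-a'|\big)$ satisfies $\E[O^2|\omega_{D^c}=\eta]\le L^2m^{2/3}$;
\item every path from $0$ to $y$ that avoids $D$ has weight at most $a+a'+Lm^{1/3}$.
\end{enumerate}
Take any $z\in D$, with $a=F(z-m\e_+)$ and $a'=F'(z+m\e_+)$. We see that $\omega_{D^c}$ is good as soon as
\begin{equation}\label{eq:crit}
\gamma\cap D\ne\emptyset,\qquad\cR_k+\|\cR_k\|_D\le L/2,\qquad\cR'_k+\|\cR'_k\|_D\le L/2 .
\end{equation}
For good $\eta$ we have $|G(0,y)-a-a'|\le\max(2O,Lm^{1/3})$. Hence, if $\eta$ and $\eta'$ are both good,
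\begin{equation}\label{eq:local}
C_D(s;\eta,\eta')\le5L^2m^{2/3}.
\end{equation}
From now on, $\delta\le1/10$ is the constant of Theorem~\ref{th:stab} for $\alpha=1/40$. The next lemma is the main step. It assumes no relation between $\eta$ and $\eta'$.

\begin{lemma}\label{le:kill}
For every $L$ there exists $c>0$ such that, for large $m$, good $\eta,\eta'$ and $0\le s\le\delta m^{-1/3}$, we have $-C_D'(s;\eta,\eta')\ge cm$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:overlap}, it suffices to find $cm$ common vertices in $D$ with probability at least $c$. We shall plant two heavy paths which attract both geodesics.

Let $o_1$ be the centre of $D$. Put $n_1=\lfloor\delta_1m\rfloor$, where $\delta_1$ is small in terms of $L$, and let $o_2=o_1+n_1\e_+$ and $U_j=o_j+B_{\delta n_1}\subseteq D$. In this proof $G$ refers to the i.i.d.\ field $\omega$ on all of $\Z^2$, while $F$, $F'$ and $O$ refer to $\tilde\omega=(\eta,\omega_D)$.

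Fix $A_0\ge8\kappa$ with $\P(A(D,m)>A_0)\le0.01$. With probability at least $1/2$, the following hold both for $(\eta,\omega)$ and for $(\eta',\omega^s)$:
\begin{itemize}
\item $O\le10Lm^{1/3}$, and $A(D,m)\le A_0$ in the i.i.d.\ field;
\item every upmost geodesic of the i.i.d.\ field from $U_1$ to $U_2$ misses at most $n_1/2$ vertices of the $\omega$-geodesic $\gamma(o_1,o_2)$.
\end{itemize}
The second item comes from Theorem~\ref{th:stab}, applied at noise $0$ and at noise $s$. Call this event $\mathcal G$.

\medskip\noindent\emph{Step 1: confinement.} On $\mathcal G$, let $w_1\in U_1$ and $w_2\in U_2$. By~\eqref{eq:unif}, $G(w_1,w_2)\ge-2A_0m^{1/3}$. Suppose that a path from $w_1$ to $w_2$ leaves $D$, and let $w$ be its last vertex before it first does so. Up to $w$, its weight is at most $(A_0-c/\delta_1)m^{1/3}$. The remainder has weight at most $A_0m^{1/3}$ in $\omega$, and at most $F(w_2)-F(w)\le20Lm^{1/3}$ in $\tilde\omega$. For small $\delta_1$, the total is below $-2A_0m^{1/3}$ in both cases. So geodesics from $w_1$ to $w_2$ stay in $D$, and they are the same in $\omega$ and $\tilde\omega$.

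\medskip\noindent\emph{Step 2: planting.} Call a path heavy if its weight is at least $(50L+2A_0)m^{1/3}$. By (E2) and~\eqref{eq:unif}, with probability bounded below there is a path from $0$ to $k\e_+$ of weight at least $k^{1/3}$ and offset $O(k^{2/3})$. Concatenate $J$ such paths, with $k=\lfloor\delta n_1/(2J)\rfloor$ and $J$ a large constant. The result fits in $U_j$ and has weight at least of order $J^{2/3}(\delta n_1)^{1/3}$. By Harris' inequality, $U_j$ therefore contains a heavy path with probability at least some $c_1>0$.

Let $\mathcal E$ be the event that both boxes contain a heavy path in both $\omega$ and $\omega^s$. Given $Z$, it is increasing in the values of $(\omega,\omega')$ on $U_1\cup U_2$, and it has probability at least $c_1^4$. By Harris' inequality and Strassen's theorem, we can raise these values so as to obtain a sample from the law conditioned on $\mathcal E$, given $Z$. The law of the raised pair of environments is at most $c_1^{-4}$ times the original law. It thus suffices to find $n_1$ common vertices for the raised pair, whenever the original pair is in $\mathcal G$.

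\medskip\noindent\emph{Step 3: attraction.} Let $\Gamma$ be a geodesic from $0$ to $y$ in the raised version of $\tilde\omega$. A path avoiding both boxes has weight at most $a+a'+20Lm^{1/3}$. Going through a heavy path gives at least $a+a'+30Lm^{1/3}$. So $\Gamma$ meets one of the boxes.

Suppose that it meets only $U_1$, and let $w$ be its last vertex there. We may ignore the raise at $w$, which is common to all continuations. The continuation used by $\Gamma$ has weight at most $F'(w)\le a'+10Lm^{1/3}$. By Step 1, a continuation through the heavy path in $U_2$ has weight at least $a'+40Lm^{1/3}$, a contradiction. The case where $\Gamma$ meets only $U_2$ is symmetric.

So $\Gamma$ has a last vertex $w_1$ in $U_1$ and a first vertex $w_2$ in $U_2$, and it sees no raised weights between them. By Step 1, we may replace this piece by the $\omega$-geodesic $\gamma(w_1,w_2)$ without lowering the weight. Hence all but $n_1/2$ vertices of $\gamma(o_1,o_2)$ lie on a geodesic from $0$ to $y$. The same holds in the raised version of $(\eta',\omega_D^s)$. Since $\gamma(o_1,o_2)\subseteq D$ has $2n_1+1$ vertices, at least $n_1$ of them are common.
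\end{proof}

\subsection{Proof of Theorem~\ref{th:poly}}

Let $k_0$ be minimal with $m_{k_0}\ge N/R$, and let $k_1$ be maximal with $m_{k_1}\le NR^{-1/2}$. Then $K=k_1-k_0\asymp\log R$, and $k_0\ge K$ because $N\ge R^3$. Let $\mathcal U$ be the union of the blocks of level $k_1$ that meet $\mathcal L(NR^{-1/4},(\log R)^{13})$. Let $\mathcal D_k$ be the collection of blocks of level $k$ in $\mathcal U$, so that $|\mathcal D_{k_0}|\le R^2$. By Lemma~\ref{le:lens},
\begin{equation}\label{eq:junk}
Q_t(T)\le CN^{2/3}R^{-1/7}+\sum_{\emptyset\ne S\subseteq\mathcal U}e^{-t|S|}\E T_S^2 .
\end{equation}

A block $D\in\mathcal D_{k_0}$ has $K$ ancestors, of levels in $(k_0,k_1]$. Let $\mathcal B_D$ be the event that, for more than $K/3$ of them, the configuration outside the ancestor is not good. This event is determined by $\omega_{D^c}$. By~\eqref{eq:crit} and Proposition~\ref{pr:multi}, applied at some $z\in D$, we can fix $L$ so that
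\begin{equation}\label{eq:bad}
\P(\mathcal B_D,\ \gamma\cap D\ne\emptyset)\le R^{-12}.
\end{equation}

\medskip\noindent\emph{The decomposition.} Order $\mathcal D_{k_1}$, order the children of every block, and extend these orders lexicographically. Put $s_k=\delta m_{k+1}^{-1/3}$. Then $s_{k_1}<\dots<s_{k_0}\le t$.

For $D\in\mathcal D_k$, let $\E_D$ denote expectation over the following pair $(\eta,\eta')$ of configurations outside $D$. The first is i.i.d., and the second is obtained from it by resampling sites independently. A site of $\mathcal U$ that precedes $D$ receives noise $s_j$, where $j\le k_1$ is the largest level at which it is outside the block containing $D$. Every other site is resampled with probability one. These laws are consistent under passing to an ancestor of $D$.

Expand covariances as in~\eqref{eq:spec}, and group the sets $S$ by the last block that they meet. This gives
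\begin{equation}\label{eq:ends}
\sum_{D\in\mathcal D_{k_1}}\E_DC_D(s_{k_1})\le\Var T,\qquad\sum_{\emptyset\ne S\subseteq\mathcal U}e^{-t|S|}\E T_S^2\le\sum_{D\in\mathcal D_{k_0}}\E_DC_D(s_{k_0}).
\end{equation}
Apply the same grouping inside $D\in\mathcal D_k$, to the functions $T(\eta,\cdot)$ and $T(\eta',\cdot)$. We obtain
\begin{equation}\label{eq:split}
C_D(s_{k-1};\eta,\eta')=\sum_{D'\text{ child of }D}\E_{D'}\big[C_{D'}(s_{k-1})\,\big|\,\eta,\eta'\big],
\end{equation}
where the conditioning is on the two configurations outside $D$.

\medskip\noindent\emph{The gain.} By Lemma~\ref{le:overlap}, $0\le C_D(s_{k-1})\le C_D(s_k)$ for all $\eta,\eta'$. If both are good, Lemma~\ref{le:kill} shows that the difference is at least $cm_k(s_{k-1}-s_k)\ge cm_k^{2/3}$. By~\eqref{eq:local} there is then a constant $c_2>0$ with
\begin{equation}\label{eq:gain}
e^{c_2}C_D(s_{k-1})\le C_D(s_k).
\end{equation}
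Let $N_D$ be the number of proper ancestors of $D$, up to level $k_1$, for which both configurations are good. By~\eqref{eq:split} and~\eqref{eq:gain}, the sum $\sum_{D\in\mathcal D_k}\E_D[e^{c_2N_D}C_D(s_k)]$ does not increase as $k$ decreases. By~\eqref{eq:ends}, it is at most $\Var T\le CN^{2/3}$ for $k=k_0$. Therefore
\[
\sum_{D\in\mathcal D_{k_0}}\E_D\big[C_D(s_{k_0})\1_{N_D\ge K/3}\big]\le CN^{2/3}e^{-c_2K/3}.
\]
If $N_D<K/3$, then $\mathcal B_D$ holds for $\eta$ or for $\eta'$, each of which is i.i.d. By Cauchy--Schwarz, \eqref{eq:crude} and~\eqref{eq:bad},
\[
\E_D\big[C_D(s_{k_0})\1_{N_D<K/3}\big]\le2(\Var T)^{1/2}\,\E\big[\Var(T|\omega_{D^c})\1_{\mathcal B_D}\big]^{1/2}\le CN^{2/3}R^{-3}.
\]
Sum this over the at most $R^2$ blocks. With~\eqref{eq:junk} and~\eqref{eq:ends}, this proves the theorem.\qed

\section{Proof of Theorem~\ref{th:main}}\label{se:exp}

In this section $y=n\e_+$.

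\subsection{The upper bound in part (ii)}

We need the comparison of travel times with random walks from~\cite{BBS,GJR}, in the form given in~\cite[Theorems~3.1 and~3.2, Lemma~4.5, Proposition~4.7]{AHT}.
\begin{enumerate}[label=(E\arabic*),start=3]
\item Let $N$ be large and $1\le\lambda\le N^{1/3}/18$. From the weights in $\{v_1\le0\}$ and auxiliary randomness, one can construct independent geometric variables $(I_j)_{|j|\le N^{2/3}}$ with the following properties. They have a common mean in $[\mu-C\lambda N^{-1/3},\mu]$ for $j\ge1$, and a common mean in $[\mu,\mu+C\lambda N^{-1/3}]$ for $j\le0$. If $h(u)=-N$ and $|x(u)|\le\lambda N^{2/3}$, then with probability at least $1-Ce^{-c\lambda^3}$ the increment $T(u,j\e_2)-T(u,(j-1)\e_2)$ is at least $I_j$ for all these $j\ge1$, and at most $I_j$ for all these $j\le0$.
\item A random walk with i.i.d.\ steps $X$ of mean $\nu\ge0$ stays non-negative for $k$ steps with probability at most $(4\sqrt{\Var(X)/k}+\nu)/\P(X\ge1)$.
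\end{enumerate}

Fix $\eps\in(0,1)$. We may assume that $\theta$ is large. Call an event negligible if its probability is $O(\theta^{-B})$ for every $B$, and write $\lesssim$ for an inequality up to a power of $\log\theta$. Put $\lambda=(\log\theta)^5$. Let $\ell$ and $W$ be the least powers of $M$ above $t^{-3}\theta^\eps$ and $\theta^{\eps'}$ respectively, where $\eps'<\eps/4$ is chosen below.

Let $\mathcal D$ be the collection of blocks of height $\ell$ that meet $\mathcal L(\sqrt{n\ell},(\log\theta)^2)$. Fix $z\in D\in\mathcal D$ and put $\rho=\min\{h(z),2n-h(z)\}$. By Proposition~\ref{pr:reg}(i), outside a negligible event,
\begin{equation}\label{eq:allreg}
\cR_k,\cR_k'\le\lambda\qquad\text{whenever }\ell\le m_k\le\rho/4 .
\end{equation}
Let $\mathcal N_z$ be the event that $F(z)+F'(z)\ge G(0,y)-4\lambda\ell^{1/3}$.

\begin{lemma}\label{le:two}
$\P(\omega\in\mathcal N_z,\ \omega^t\in\mathcal N_z)\lesssim(W\ell/\rho)^{4/3}$.
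\end{lemma}

\begin{proof}
Use coordinates centred at $z$, and write $\langle\xi,k\rangle$ for the vertex with offset $\xi$ and height $k$. Consider the scales $m'=\ell W^i$ and $m=Wm'\le\rho/4$, with $i\ge0$. The number of such $i$ is bounded in terms of $\eps'$. Let $\mathbb X$ be the set of multiples of $m'^{2/3}$ in $[-\lambda m^{2/3},\lambda m^{2/3}]$, and define
\begin{gather*}
P_{a,b}(\xi)=G\big(\langle a,-2m\rangle,\langle\xi,-4m'\rangle\big)+G\big(\langle\xi,4m'\rangle,\langle b,2m\rangle\big),\\
\Gamma_i=\min_{a,b\in\mathbb X}\max_{\xi\in\mathbb X}\big(P_{a,b}(\xi)-P_{a,b}(0)\big).
\end{gather*}
The variables $\Gamma_i$ depend on disjoint sets of sites. Put $\beta=(\log\theta)^{12}m'^{1/3}$. By Proposition~\ref{pr:reg}(ii), outside a negligible event, moving the endpoints of any of these travel times by elements of $B_{6m'}$ changes it by at most $\beta/10$. We call this rounding. Let $f_i=\min\{1,(2-\Gamma_i/\beta)_+\}$.

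\medskip\noindent\emph{Step 1: on $\mathcal N_z$ we have $f_i=1$, outside a negligible event.} Let $u$ and $v$ be the vertices at heights $-2m$ and $2m$ on a best path through $z$ between the corners of the square. By~\eqref{eq:allreg}, their offsets are at most $\lambda m^{2/3}$ in absolute value. On $\mathcal N_z$,
\[
G(u,\langle\xi,0\rangle)+G(\langle\xi,0\rangle,v)\le G(u,z)+G(z,v)+4\lambda\ell^{1/3}\qquad\text{for all }\xi\in\mathbb X.
\]
Rounding gives $\Gamma_i\le\beta$.

\medskip\noindent\emph{Step 2: $\E f_i\lesssim W^{-2/3}$.} Suppose that $\Gamma_i\le2\beta$, with the minimum attained at $a,b$. Put $u=\langle a,-2m\rangle$, $v=\langle b,2m\rangle$ and $S_j=T(u,j\e_2)+T(j\e_2+\e_1,v)$. Since $k:=m^{2/3}\le m'$, rounding gives $S_j-S_0\le3\beta$ for $|j|\le k$.

Apply (E3), and its image under $w\mapsto\e_1-w$, with a union bound over $a,b$. This gives independent families $(I_j)$ and $(I'_j)$ that do not depend on $a,b$. Outside a negligible event, $S_j-S_{j-1}$ is at least $I_j-I'_{1-j}$ for $j\ge1$, and at most $I_j-I'_{1-j}$ for $j\le0$. So two independent integer-valued random walks, with drifts in $[-C\lambda m^{-1/3},0]$, both stay at or below $3\beta$ for $k$ steps.

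Let $\tau$ be the first time that such a walk is positive. By (E4), $\E[\tau\wedge k]\le Ck\lambda m^{-1/3}$. If the walk stays at or below $3\beta$ for $k$ steps, then its first $\lfloor3\beta\rfloor+1$ ladder intervals, each truncated at $k$, have total length at least $k$. By Markov's inequality this has probability at most $C\beta\lambda m^{-1/3}\lesssim W^{-1/3}$. Multiplying the bounds for the two walks proves the claim.

\medskip\noindent\emph{Step 3: $Q_t(f_i)\lesssim W^{-4/3}$.} Let $\Sigma$ be the sum of the $2|\mathbb X|^2\lesssim W^{4/3}$ travel times that define $\Gamma_i$. The functions $2\Sigma/\beta\pm f_i$ are increasing. Theorem~\ref{th:poly} applies to each term of $\Sigma$, with $R\ge\theta^{\eps/3}$. By Lemma~\ref{le:newman} and the triangle inequality for $\sqrt{Q_t}$,
\[
Q_t(f_i)\le4\beta^{-2}Q_t(\Sigma)\lesssim W^{10/3}\theta^{-c\eps}.
\]
This is at most $W^{-4/3}$ if $\eps'$ is small enough.

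\medskip
By Steps 2 and 3, $\E[f_if_i^t]\lesssim W^{-4/3}$. Multiply over $i$, using independence, and apply Step 1.
\end{proof}

Let $\tilde T$ be the value of $T=T_n$ after resampling $D$. Outside a negligible event, \eqref{eq:allreg} holds before and after the resampling. In both configurations, $F+F'$ is then within $2\lambda\ell^{1/3}$ of the same number throughout $D$. Hence $|T-\tilde T|\le4\lambda\ell^{1/3}\1_{\mathcal N_z}$. So $\nabla_D=T-\E[T|\omega_{D^c}]$ satisfies the same bound, up to an error of $L^2$ norm $O(n^{1/3}\theta^{-B})$ for every $B$. By Lemma~\ref{le:two},
\[
\sum_{S\cap D\ne\emptyset}e^{-t|S|}\E T_S^2=\E[\nabla_D\nabla_D^t]\lesssim\ell^{2/3}(W\ell/\rho)^{4/3}.
\]
The number of blocks in $\mathcal D$ with $\rho\in[r,2r]$ is $\lesssim(r/\ell)^{5/3}$. Summing over dyadic $r$ and using Lemma~\ref{le:lens},
\[
Q_t(T_n)\lesssim(n\ell)^{1/3}+W^{4/3}\ell^{2/3}(n/\ell)^{1/3}\le Cn^{2/3}\theta^{-1+2\eps/3}.
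\]
Since $\Var T_n\ge cn^{2/3}$, the upper bound follows.

\subsection{The lower bound in part (ii)}

We first show, by a greedy lattice animal argument, that the geodesic sees a typical environment on average. Let $D(z)$ denote the block containing $z$, at the level under consideration.

\begin{lemma}\label{le:greedy}
Let $m=m_k\le n$. Let $\xi_D\ge0$ be variables with exponential tails, indexed by the blocks of level $k$, such that $\xi_D$ depends only on heights within $3m$ of $D$. Then $\E\sum_{z\in\gamma}\xi_{D(z)}\le Cn$.
\end{lemma}

\begin{proof}
We may assume that $\xi_D\ge3A(D,m)$. In the $j$th layer of blocks, $\gamma$ visits an interval of $N_j$ blocks. Let $\xi_j$ be the largest $\xi_D$ in this interval. Cut $\gamma$ at its extreme offsets in the layer. By~\eqref{eq:unif}, its weight across the layer is at most $(\xi_j-cN_j^2+C)m^{1/3}$. Hence
\[
\sum_j\xi_j\le\sum_j(2\xi_j-cN_j^2)+Cn/m-m^{-1/3}G(0,n\e_+).
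\]
For a deterministic sequence of intervals and a small $c'>0$, finite-range dependence gives $\E\exp(2c'\sum_j\xi_j)\le\prod_jCN_j$. Consecutive intervals overlap or touch, so at most $\prod_jCN_j^2$ sequences have given lengths. Summing over sequences shows that $\E\exp(c'\sum_j(2\xi_j-cN_j^2))\le C^{n/m}$. By Jensen's inequality and (E1), $\E\sum_j\xi_j\le Cn/m$. Each layer contains at most $m$ vertices of $\gamma$.
\end{proof}

Suppose first that $t$ is below a small constant. Let $m=m_k$ be maximal with $t\le\frac\delta2m^{-1/3}$. Then $m$ is large, $m\asymp t^{-3}$ and $m\le n/1000$. Let $\mathcal C$ be the collection of blocks of level $k$ that meet $\{n/2\le h\le3n/2,\ |x|\le\Lambda n^{2/3}\}$.

Choose a vertex of $\gamma$ with uniform height in $[n/2,3n/2]$, and let $D$ be its block. For a large constant $\Lambda$, we have $D\in\mathcal C$ with probability at least $0.9$. Consider $H_k$, $\bar A_k$ and $\|\bar A_k\|_D$, computed at the centre of $D$. Apply Lemma~\ref{le:greedy} at level $k$ to the last two variables. At each level $i>k$, apply it to the maximum of $A_i$ over all centres $z$ in a block; this maximum has exponential tails by Lemma~\ref{le:unif}. It follows that the three variables, and their reflections, have bounded expectation on $\{D\in\mathcal C\}$.

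By Markov's inequality and Lemma~\ref{le:det}, there is an $L$, independent of $k$, such that $D\in\mathcal C$ and~\eqref{eq:crit} hold with probability at least $1/2$. Writing $g_D=\P(\omega_{D^c}\text{ is good})$, we obtain $\sum_{D\in\mathcal C}g_D\ge cn/m$.

For good $\eta,\eta'$, integrating Lemma~\ref{le:kill} from $t$ to $\delta m^{-1/3}$ gives $C_D(t)\ge cm^{2/3}$. Keep only the sets $S$ in~\eqref{eq:spec} that lie in a single block. With $\eta,\eta'$ independent, Cauchy--Schwarz and $|\mathcal C|\le C(n/m)^{5/3}$ give
\[
Q_t(T_n)\ge\sum_{D\in\mathcal C}\E\,C_D(t;\eta,\eta')\ge cm^{2/3}\sum_{D\in\mathcal C}g_D^2\ge cm^{2/3}(n/m)^{1/3}\ge cn^{2/3}\theta^{-1}.
\]

Suppose now that $t$ is bounded below. We have $\P(v\in\pi_n\cap\pi_n^s)\ge\P(v\in\pi_n)^2$ by~\eqref{eq:spec}. Integrating Lemma~\ref{le:overlap} over $s\ge t$ gives $Q_t(T_n)\ge c\sum_v\P(v\in\pi_n)^2$. With probability at least $1/2$, the geodesic lies in a fixed set of $O(n^{5/3})$ vertices. By Cauchy--Schwarz, the sum is at least $cn^{1/3}$, as required.

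\subsection{Part (i) and Corollary~\ref{cor:main}}

We have $\Var T_n-Q_t(T_n)=\frac12\E(T_n-T_n^t)^2\le Ctn$ by Lemma~\ref{le:moments}. By Lemma~\ref{le:overlap} and Theorem~\ref{th:stab}, the same quantity is at least $cn\min\{t,\delta n^{-1/3}\}$. For bounded $n$, the common endpoints give this bound. This completes the proof of Theorem~\ref{th:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) Expand $T_S$ in terms of the bits. Every term involves at least one bit from each site of $S$, and no other bits. So the covariance under bit-resampling is at most $Q_t(T_n)$.

(ii) Let $X=n^{-1/3}G(0,n\e_+)$. For Lipschitz $f$ and $g$, Cauchy--Schwarz and Lemma~\ref{le:newman} give $|\Cov(f(X),g(X^t))|\le C_{f,g}\,Q_t(X)\to0$. Now apply (E2).

(iii) By Lemma~\ref{le:overlap} and convexity, $\E|\pi_n\cap\pi_n^t|\le Ct^{-1}Q_{t/2}(T_n)$.

(iv) If $f(\omega_v)$ has mean zero, then $\E[f(\omega_v)|\mathcal F]=pf(0)+qf(1+X)$ with $X$ geometric. Its variance is at most $q^2\E f(1+X)^2\le q\,\E f(\omega_v)^2$. Tensorising gives $\Var(\E[T_n|\mathcal F])\le Q_t(T_n)$ for $e^{-t}=q$.
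\end{proof}

\section{Open problems}\label{se:open}

The two bounds in Theorem~\ref{th:main}(ii) differ by a factor $\theta^\eps$, which we have not been able to remove. We expect the lower bound to be sharp.

\begin{problem}
Show that $\Corr(T_n,T_n^t)\le C/(tn^{1/3})$ for $n^{-1/3}\le t\le1$.
\end{problem}

At $t=\theta n^{-1/3}$ with $\theta$ fixed, the correlation stays away from $0$ and $1$. The next question is related to the uniqueness of the limiting dynamics in~\cite{Bha}.

\begin{problem}
Show that $\Corr(T_n,T_n^{\theta n^{-1/3}})$ converges as $n\to\infty$, and describe the limit.
\end{problem}

Exact solvability enters the proof of Theorem~\ref{th:poly} through (E1), (E2) and the near-tie estimate of Lemma~\ref{le:ties}.

\begin{problem}
For general weight distributions, derive the threshold $n^{-1/3}$ from curvature and one-point estimates alone.
\end{problem}

\end{document}
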